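# On entropic repulsion in anharmonic crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the gradient interface model on $\mathbb Z^d$, $d\ge2$, with an even, uniformly convex potential. We find the exact logarithmic asymptotics of the probability that the interface stays above a hard wall, together with the height and the shape of the repelled interface. Such results were known for Gaussian interfaces, and Deuschel and Giacomin obtained the orders of magnitude in the general case. In dimension two, the rate turns out not to depend on the potential. In higher dimensions it involves both the homogenized stiffness and a nonlinear capacity of a lattice point, and it need not converge under the Gaussian normalization. The proof rests on the principle, developed by Augeri after Borell and Ledoux, that certain large deviations are created by translations. We also obtain a large deviations principle for profiles of small slope, and the first order of the maximum for $d\ge3$.

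## 1 Introduction

In [3], Augeri showed that the method of Borell and Ledoux for Wiener chaoses [21] accounts for several heavy-tail phenomena in random matrices and last-passage percolation. The lower bound in this method is the cost of a translation. For the upper bound, an inf-convolution inequality decomposes any sample which is not too unlikely into a typical sample and a translation of bounded cost. It then remains to describe the effect of these translations on a typical sample, uniformly in the translation.

Here we apply this method to a question on random interfaces. More precisely, let $\phi$ be a real field on a box of size $N$ in $\mathbb Z^d$, with zero boundary values and Hamiltonian $\sum V(\nabla\phi)$. If $\phi$ is conditioned to be non-negative on a macroscopic region, it moves away from the wall to leave room for its downward spikes. The problem of *entropic repulsion* is to find the probability of this event and the height that the field reaches. We refer to [15] and [27] for surveys.

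For quadratic $V$, the problem was solved by Bolthausen, Deuschel and Zeitouni [6] and Deuschel [12] when $d\ge3$, and by Bolthausen, Deuschel and Giacomin [5] when $d=2$. For uniformly convex $V$, Deuschel and Giacomin [13] proved bounds of the right order. For a wall away from the boundary, the logarithm of the probability is of order $-N^{d-2}\log N$ if $d\ge3$, and $-(\log N)^2$ if $d=2$. The heights are of order $\sqrt{\log N}$ and $\log N$ respectively. The constants in these bounds do not match, and to our knowledge the exact asymptotics have remained open in every dimension $d\geq 2$.

Several neighbouring questions have been answered. The fluctuations of $\phi$ are asymptotically Gaussian [26, 17, 25], and large deviations of volume order are governed by the surface tension [14], which is $C^2$ by [2]. Belius and Wu [4] found the first order of the maximum for $d=2$. Magazinov and Peled [23] estimated one-point tails for a wider class of potentials, up to constants in the exponent. Chiarini and Pasqui [8] treated the hard wall for a Gaussian field with random conductances.

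We will determine the exact asymptotics for all $d\ge2$. Two kinds of translations appear. The interface is lifted by a translation of vanishing slope, whose cost is homogenized. For $d\ge3$, the spikes are created by translations of large slope and bounded support, whose cost is given by $V$ itself.

## 2 Main results

Throughout, $d\ge2$ and $V\in C^2(\mathbb R)$ is even, with $V(0)=0$ and
$$0<c_-\le V''\le c_+<\infty .$$
Let $Q=(-1,1)^d$ and $\Lambda_N=NQ\cap\mathbb Z^d$. We denote by $\mathcal H_N$ the space of real functions on $\mathbb Z^d$ which vanish outside $\Lambda_N$. We write $\nabla_j\phi(x)=\phi(x+e_j)-\phi(x)$, $\nabla^*$ for the adjoint of $\nabla$, and $L=\nabla^*\nabla$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_p$ refer to counting measure. The law of the interface is the probability measure on $\mathcal H_N$ given by
$$\mu_N(d\phi)=Z_N^{-1}e^{-H(\phi)}d\phi,\qquad H(\phi)=\sum_{x\in\mathbb Z^d}\sum_{j=1}^dV(\nabla_j\phi(x)).$$

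We denote by $\bar a>0$ the homogenized stiffness of the model at zero slope. Its definition is recalled in (4.3). It is the constant of the central limit theorem [26, 17], and $\bar a=\kappa$ when $V(s)=\kappa s^2/2$. Finally, let $\gamma_N=1$ if $d\ge3$, and $\gamma_N=\log N$ if $d=2$.

Our first result gives the cost of lifting the interface.

**Theorem 2.1.** *Assume that $s_N^2/\gamma_N\to\infty$ and $s_N/N\to0$. Under $\mu_N$, the profile*
$$\Phi_N(\xi)=s_N^{-1}\phi(\lfloor N\xi\rfloor),\qquad \xi\in Q,$$
*satisfies a large deviations principle in $L^2(Q)$, with speed $v_N=N^{d-2}s_N^2$ and good rate function*
$$\mathcal E(u)=\frac{\bar a}2\int_Q|\nabla u|^2\ \text{ if }u\in H_0^1(Q),\qquad \mathcal E(u)=+\infty\ \text{ otherwise.}$$

### 2.1 Application to entropic repulsion

Let $D$ be a non-empty open set with Lipschitz boundary and $\overline D\subset Q$. We set
$$D_N=\{\lfloor N\xi\rfloor:\xi\in D\},\qquad \Omega_N^+(D)=\{\phi\ge0\text{ on }D_N\},$$
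$$\operatorname{cap}(D)=\min\Big\{\int_Q|\nabla u|^2:\ u\in H^1_0(Q),\ u\ge1\text{ a.e. on }D\Big\}.$$
The unique minimizer is the equilibrium potential $u_D$. As $\partial D$ is Lipschitz, the infimum is the same over functions $u\in C_c^\infty(Q)$ with $u>1$ on $\overline D$.

For $d\ge3$, we define the cost of a spike of height $t$ by
$$I(t)=\inf\{H(h):\ h\text{ finitely supported},\ h(0)=t\}.$$
This function is even and convex, and $ct^2\le I(t)\le Ct^2$ by transience. The *repulsion height* $t_N>0$ is defined by
$$I(t_N)=2\log N\quad\text{if }d\ge3,\qquad t_N=\sqrt{\frac2{\pi\bar a}}\,\log N\quad\text{if }d=2 .$$

**Theorem 2.2.** *For every $d\ge2$,*
$$\lim_{N\to\infty}\frac{1}{N^{d-2}t_N^2}\log\mu_N(\Omega_N^+(D))=-\frac{\bar a}2\operatorname{cap}(D).$$
*Moreover, under $\mu_N(\,\cdot\mid\Omega_N^+(D))$, the profile $t_N^{-1}\phi(\lfloor N\cdot\rfloor)$ converges in probability to $u_D$ in $L^2(Q)$.*

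The height is the same when the wall fills the whole box.

**Theorem 2.3.** *Under $\mu_N(\,\cdot\mid\phi\ge0\text{ on }\Lambda_N)$, the profile $t_N^{-1}\phi(\lfloor N\cdot\rfloor)$ converges in probability to $1$ in $L^2(Q)$.*

**Remarks 2.4.** (a). For $d=2$ the stiffness cancels. For every $V$,
$$\log\mu_N(\Omega_N^+(D))\sim-\frac1\pi\operatorname{cap}(D)(\log N)^2 .$$

(b). Let $d\ge3$, and let $G_0$ be the diagonal value of the Green function of $L$ on $\mathbb Z^d$. By Lemma 6.2, up to an error $\varepsilon t^2$, one can compute $I(t)$ using functions supported in a box which depends only on $\varepsilon$. Hence, if $V(ts)/t^2\to\kappa s^2/2$ locally uniformly along a sequence $t\to\infty$, then $I(t)\sim\kappa t^2/(2G_0)$ along this sequence. In particular, if $V(s)\sim\kappa s^2/2$ at infinity, then
$$\log\mu_N(\Omega_N^+(D))\sim-2\,\frac{\bar a}{\kappa}\,G_0\operatorname{cap}(D)\,N^{d-2}\log N .$$
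The Gaussian formula is the case $\bar a=\kappa$.

(c). Let $d\ge3$ and $c_-<c_+$. Suppose that $V''$ is alternately equal to $c_-$ and $c_+$ on intervals $[b_j,b_j']$, with $b_j\to\infty$ and $b_j'/b_j\to\infty$. Since $t_{N+1}/t_N\to1$, remark (b) shows that $t_N^2/\log N$ does not converge. Thus the gap between the constants in [13] cannot always be closed at speed $N^{d-2}\log N$.

### 2.2 The maximum

The study of the spikes also gives the following law of large numbers.

**Theorem 2.5.** *Define $m_N>0$ by $I(m_N)=d\log N$ if $d\ge3$, and let $m_N=t_N$ if $d=2$. Under $\mu_N$, $\max\phi/m_N\to1$ in probability.*

**Remark 2.6.** For $d=2$ and Lipschitz $V''$, this is the theorem of Belius and Wu [4]. We include a proof because we need a local version, and because we only assume that $V$ is $C^2$.

In every dimension, $t_N$ is the depth of the deepest spike in a cube of side $N^{2/d}$. This is, up to a logarithm when $d=2$, the critical spacing for perforated domains in the sense of Cioranescu and Murat [9]. Slightly shallower spikes are so numerous that a translation of energy $O(N^{d-2}t_N^2)$ cannot lift them without lifting all of $D_N$. This fact plays the role of the uniform deterministic equivalent of [3]. It replaces the Gaussian conditioning arguments of [6] and [5].

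### 2.3 Organization of the paper

Section 3 collects the known inequalities that we use. In Section 4 we show that a weak external field acts on the interface as a translation, and in Section 5 we deduce Theorem 2.1. Section 6 deals with the spikes and contains the proof of Theorem 2.5. The deterministic equivalent is established in Section 7. Theorems 2.2 and 2.3 are proved in Section 8.

The constants $c,C>0$ do not depend on $N$ and may change from line to line.

## 3 Inf-convolution and regularity inequalities

For a function $f$ on $\Lambda_N$, let $\mu_N^f$ be the probability measure proportional to $e^{\langle f,\phi\rangle}\mu_N(d\phi)$. We write $E^f$ for its expectation and $E=E^0$. Note that $\mu_N$ is symmetric under $\phi\mapsto-\phi$. The admissible translations will be the balls
$$\mathcal B_r=\{h\in\mathcal H_N:\|\nabla h\|_2^2\le r\}.$$
The next lemma is the deviation inequality associated with Maurey's $\tau$-property [24].

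**Lemma 3.1.** *Let $A,A'$ be Borel sets such that $\|\nabla(\phi-\phi')\|_2^2\ge r$ for all $\phi\in A$ and $\phi'\in A'$. Then $\mu_N(A)\mu_N(A')\le e^{-c_-r/4}$. In particular, for closed $A$,*
$$\mu_N(\phi\notin A+\mathcal B_r)\le e^{-c_-r/4}/\mu_N(A).\tag{3.1}$$

*Proof.* Uniform convexity gives
$$\tfrac12H(\phi)+\tfrac12H(\phi')-H\big(\tfrac{\phi+\phi'}2\big)\ge\tfrac{c_-}8\|\nabla(\phi-\phi')\|_2^2.$$
Apply the Prékopa–Leindler inequality to $1_Ae^{-H}$, $1_{A'}e^{-H}$ and $e^{-H-c_-r/8}$. ∎

### 3.1 Variance and correlation inequalities

Let $G_N$ be the Green function of $L$ in $\Lambda_N$ with zero boundary values. Consider a probability measure on $\mathcal H_N$ with density $e^{-U}$, where $U-\frac c2\|\nabla\phi\|_2^2$ is convex. The Brascamp–Lieb inequality [7] states that
$$\operatorname{Var}\langle g,\phi\rangle\le c^{-1}\langle g,G_Ng\rangle .\tag{3.2}$$
Applied to all the measures $\mu_N^{f+sg}$, it bounds the Laplace transform and yields, for $t\geq0$,
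$$\mu_N^f\big(\langle g,\phi-E^f\phi\rangle\ge t\big)\le\exp\Big(-\frac{c_-t^2}{2\langle g,G_Ng\rangle}\Big).\tag{3.3}$$

We recall some estimates from [20, Chapter 4]. If $d\ge3$, then $0\le G_N(y,z)\le C(1+|y-z|)^{2-d}$. If $d=2$, the potential kernel $\mathfrak g$ satisfies
$$L\mathfrak g=-\delta_0,\qquad \mathfrak g(y)=\tfrac1{2\pi}\log|y|+c_0+O(|y|^{-2}).\tag{3.4}$$
Comparison with a half-plane then gives, for $y,z$ within distance $2R$ of the same side of the square,
$$0\le G_N(y,z)\le C+C\log_+\frac{R}{1+|y-z|}.\tag{3.5}$$
In all dimensions, $E\phi(x)^2\le C\gamma_N$.

Since $V$ is convex, $\mu_N^f$ satisfies the FKG inequality, and it is stochastically increasing in the boundary values. Both facts remain true after conditioning on a product of half-lines (see [13, 15]).

### 3.2 Parabolic estimates

Let $b_j(t,x)\in[c_-,c_+]$ be continuous in $t$, and consider the equation
$$\partial_tw+\nabla^*(b\nabla w)=f.\tag{3.6}$$
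We use the discrete De Giorgi–Nash estimates (see [17, Appendix B] and [11]). The constants $C$ and $\alpha\in(0,1)$ depend only on $d,c_-,c_+$.

**(N1)** The fundamental solution on $\mathbb Z^d$, over a time interval of length $t$, is at most $Ct^{-d/2}$.

**(N2)** If (3.6) holds in $(-r^2,0]\times(x+[-r,r]^d)$ and $|y-x|\le r/2$, then
$$|w(0,x)-w(0,y)|\le C(|x-y|/r)^\alpha\sup|w|+Cr^2\|f\|_\infty,$$
where the supremum is over the cylinder and its neighbouring sites.

The usual statement of (N2) has $f=0$. The general case follows by subtracting the solution with zero parabolic boundary values, which is bounded by $r^2\|f\|_\infty$.

## 4 External fields as translations

Let $r_N=\exp(\sqrt{\log N})$. We say that $h\in\mathcal H_N$ is *supported in the bulk* if its support is at distance at least $r_N$ from $\Lambda_N^c$. We set
$$\mathcal R(h)=\|Lh\|_2+\|\nabla h\|_4^2 .$$
In the Gaussian case, the external field $\bar aLh$ translates the interface exactly by $h$. The aim of this section is to show that this remains approximately true when $\mathcal R(h)$ is small.

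**Proposition 4.1.** *Let $v_N>0$. Let $h=h_N$ be supported in the bulk, with $\|\nabla h\|_2^2=O(v_N)$ and $\mathcal R(h)^2=o(v_N)$, and let $f=\bar aLh$. Then:*

*(i) $\|\nabla(E^f\phi-h)\|_2^2=o(v_N)$;*

*(ii) $\log Ee^{\langle f,\phi\rangle}=\frac{\bar a}2\|\nabla h\|_2^2+o(v_N)$;*

*(iii) the coupling $(\phi,\phi^f)$ of $\mu_N$ and $\mu_N^f$ defined below satisfies $\mathbb E\|\phi^f-\phi-h\|_2^2=o(N^2v_N)$.*

As the sequence $h_N$ is arbitrary, these estimates are uniform over any family which satisfies the assumptions uniformly.

The proof combines the coupling of Funaki and Spohn [16] with a two-scale expansion and the classical flux correctors of homogenization [18]. Quantitative arguments of this kind for the present model are developed in [2] and [1]. Related Laplace estimates are proved in [10] under stronger assumptions on $V$.

### 4.1 The stationary environment

Let $(W_t(x))_{t\in\mathbb R}$, $x\in\mathbb Z^d$, be independent Brownian motions, with law $\mathbb P$. For a cube $\Lambda$, consider
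$$d\phi_t=\big(f-\nabla^*V'(\nabla\phi_t)\big)dt+\sqrt2\,dW_t\ \text{ in }\Lambda,\qquad\phi_t=0\ \text{ outside }\Lambda.\tag{4.1}$$
The drift is Lipschitz and strictly contracting. Starting from time $-\infty$, we obtain a stationary solution which is a function of the increments of $W$. For $\Lambda=\Lambda_N$ we call it $\phi^f$, or $\phi$ if $f=0$. Its law at each time is $\mu_N^f$. For a general cube and $f=0$ we call it $\phi^\Lambda$. The difference of two solutions solves an equation of the form (3.6) on their common domain. When the time is omitted, it is $0$.

**Lemma 4.2.** *There is an $\mathbb R^d$-valued field $\eta(t,x)$, which is a function of the increments of $W$ commuting with space-time shifts, such that $\mathbb E|\nabla\phi(x)-\eta(x)|^2\to0$ uniformly over $x$ at distance at least $r_N/2$ from $\Lambda_N^c$.*

*Proof.* Let $\Lambda,\Lambda'$ be cubes of side at most $R$ which contain $x+[-r,r]^d$, with $r\ge2$. By (3.3) and (4.1), the supremum of $|\phi^\Lambda_t(y)|$ over a unit time interval has $L^q(\mathbb P)$ norm at most $C_q\sqrt{\log R}$, for every $q\ge2$. The supremum over the cylinder of (N2) therefore has $L^2$ norm at most $C_qr^{(d+2)/q}\sqrt{\log R}$. Taking $q$ large and applying (N2) to $\phi^\Lambda-\phi^{\Lambda'}$, we get
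$$\|\nabla\phi^\Lambda(x)-\nabla\phi^{\Lambda'}(x)\|_{L^2(\mathbb P)}\le Cr^{-\alpha/2}\sqrt{\log R}.$$
Hence $\nabla\phi^\Lambda(x)$ converges along concentric cubes of dyadic sizes. The limit $\eta(x)$ does not depend on their centre, so it commutes with shifts. Summing over dyadic scales bounds the $L^2$ distance in the statement by $Cr_N^{-\alpha/2}\sqrt{\log N}$, which tends to $0$. ∎

### 4.2 Correctors

We identify a square-integrable function of the increments of $W$ with the stationary field obtained by shifting it. Then $\nabla_j$, $\nabla_j^*$, $L$ and the skew-adjoint generator $\partial_t$ of time shifts are commuting normal operators on $L^2(\mathbb P)$. By ergodicity of the spatial shifts, the kernel of $L$ consists of the constants.

By the spectral theorem,
$$\Gamma=c_+\nabla(\partial_t+c_+L)^{-1}\nabla^*,$$
set equal to zero on constants, is a contraction of $L^2(\mathbb P)^d$. Indeed, its symbol is $c_+\omega\omega^*/(i\tau+c_+|\omega|^2)$, where $\omega$ and $i\tau$ are the symbols of $\nabla$ and $\partial_t$.

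Let $a$ be the diagonal matrix with entries $V''(\eta_j)$. Since $0\le1-a/c_+\le1-c_-/c_+$, there is for each $i\leq d$ a unique solution of
$$\psi^i=\Gamma\big[(1-a/c_+)(e_i+\psi^i)\big].\tag{4.2}$$
It has mean zero. Put $q^i=a(e_i+\psi^i)$. The law of the conductances $a$ is invariant under the symmetries of the lattice. By uniqueness in (4.2), the matrix with columns $\mathbb Eq^i$ commutes with all signed permutations, so it is scalar. We define $\bar a$ by
$$\mathbb Eq^i=\bar a\,e_i.\tag{4.3}$$

**Lemma 4.3.** *We have $\bar a\ge c_-$. For every $\varepsilon>0$ there are centered stationary fields $\theta^i_j$ and $\sigma^i_{lj}=-\sigma^i_{jl}$ in $L^2(\mathbb P)$, with $\theta^i_j$ in the domain of $\partial_t$, such that*
$$\|\nabla\nabla^*\theta^i-\psi^i\|_{L^2(\mathbb P)}\le\varepsilon,\qquad\Big\|\bar a\delta_{ij}+\sum_l\nabla_l^*\sigma^i_{lj}-\partial_t\theta_j^i-q_j^i\Big\|_{L^2(\mathbb P)}\le\varepsilon .$$

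*Proof.* We drop the superscript $i$. Let $\Pi$ be the spectral projection of $L$ on $[\delta,\infty)$, where $\delta>0$, and set
$$\chi=(\partial_t+c_+L)^{-1}\nabla^*\Pi\big[(c_+-a)(e_i+\psi)\big].$$
By (4.2), $\nabla\chi=\Pi\psi$. It follows that $(\partial_t+c_+L)\chi=c_+L\chi-\nabla^*\Pi q$, that is, $\partial_t\chi=-\nabla^*\Pi q$. Define
$$\theta_j=L^{-1}\nabla_j\chi,\qquad\sigma_{lj}=L^{-1}(\nabla_l\Pi q_j-\nabla_j\Pi q_l).$$
Then $\nabla\nabla^*\theta=\Pi\psi$ and $\sum_l\nabla_l^*\sigma_{lj}-\partial_t\theta_j=\Pi q_j$. As $\delta\to0$, we have $\Pi\psi\to\psi$ and $\Pi q\to q-\bar ae_i$, which gives the two estimates.

Finally, $\mathbb E[\Pi\psi\cdot q]=-\mathbb E[\chi\,\partial_t\chi]=0$. Letting $\delta\to0$, we obtain $\bar a=\mathbb E[(e_i+\psi)\cdot a(e_i+\psi)]\ge c_-$. ∎

### 4.3 The energy estimate

*Proof of Proposition 4.1.* For a random field $F$, write $[F]=(\mathbb E\|F\|_2^2)^{1/2}$. Fix $\varepsilon>0$, take the fields of Lemma 4.3, and put $g=\nabla h$. Define
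$$k=\sum_i\nabla^*(\theta^ig_i),\qquad J_j=\bar ag_j+\sum_i\Big(\sum_l\nabla_l^*(\sigma_{lj}^ig_i)-g_i\,\partial_t\theta^i_j\Big).$$
Then $k\in\mathcal H_N$, $\mathbb Ek=0$ and $[k]\le C_\varepsilon\|g\|_2$. As $\sigma^i$ is antisymmetric, we have the exact identity
$$\partial_tk+\nabla^*J=\bar aLh=f.$$

The process $z=\phi^f-\phi-h-k$ takes values in $\mathcal H_N$. It is stationary in time and differentiable in $L^2(\mathbb P)$, and in $\Lambda_N$ it satisfies
$$\partial_tz=-\nabla^*\big(V'(\nabla\phi^f)-V'(\nabla\phi)-J\big).$$
Stationarity gives $\mathbb E\langle z,\partial_tz\rangle=0$. Since $\nabla\phi^f=\nabla(\phi+h+k)+\nabla z$ and $V''\ge c_-$, the Cauchy–Schwarz inequality yields
$$c_-[\nabla z]\le\big[V'(\nabla\phi+\nabla h+\nabla k)-V'(\nabla\phi)-J\big].\tag{4.4}$$

Let $p=\sum_i(e_i+\psi^i)g_i$. We expand $\nabla k$ and $J$ by the discrete Leibniz rule. A term in which a difference falls on $g$ has norm at most $C_\varepsilon\|\nabla g\|_2$, and $\|\nabla g\|_2=\|Lh\|_2$ by Plancherel's identity. The other terms are described by Lemma 4.3. We obtain
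$$[\nabla h+\nabla k-p]+[J-ap]\le C\varepsilon\|g\|_2+C_\varepsilon\|Lh\|_2.\tag{4.5}$$
As $V'$ is Lipschitz, it remains to estimate $F=V'(\nabla\phi+p)-V'(\nabla\phi)-ap$.

We have $|p|\le Z|g|$, where $Z^2=\sum_i|e_i+\psi^i|^2$ is stationary and integrable. At a site where $|g|\le\delta$,
$$|F_j|\le|g|\,Z\sup_{|s|\le\delta Z+|\nabla\phi-\eta|}|V''(\eta_j+s)-V''(\eta_j)|.$$
The supremum is at most $c_+$. By Lemma 4.2, it tends to $0$ in probability as $\delta\to0$ and $N\to\infty$, uniformly on the support of $g$. So for $\delta=\delta(\varepsilon)$ and large $N$, we have $\mathbb E|F|^2\le\varepsilon^2|g|^2$ at these sites. At the other sites, $\mathbb E|F|^2\le C|g|^2\le C\delta^{-2}|g|^4$. Together with (4.4) and (4.5), this gives
$$[\nabla z]\le C\varepsilon\|\nabla h\|_2+C_\varepsilon\mathcal R(h)\qquad\text{for }N\ge N_0(\varepsilon),\tag{4.6}$$
where $C$ does not depend on $\varepsilon$, and no constant depends on $h$.

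Since $\mathbb Ez=E^f\phi-h$, part (i) follows from (4.6) and Jensen's inequality. The Poincaré inequality gives $[z+k]\le CN[\nabla z]+C_\varepsilon\|g\|_2$, which proves (iii). For (ii), we write
$$\log Ee^{\langle f,\phi\rangle}=\int_0^1\bar a\,\langle\nabla h,\nabla E^{sf}\phi\rangle\,ds$$
and apply (i) to $sh$, uniformly in $s\in[0,1]$. ∎

## 5 Large deviations

We now deduce Theorem 2.1. Proposition 4.1 gives the exact cost of a translation, and Lemma 3.1 provides compactness.

*Proof of Theorem 2.1.* The rate function is good by Rellich's theorem. For $u\in C_c^\infty(Q)$, let
$$h=s_Nu(\cdot/N),\qquad f=\bar aLh.\tag{5.1}$$
We have $\frac{\bar a}2\|\nabla h\|_2^2=(\mathcal E(u)+o(1))v_N$ and $\mathcal R(h)^2=O(v_Ns_N^2/N^2)$. Thus Proposition 4.1 applies, and
$$\log Ee^{\langle f,\phi\rangle}=(\mathcal E(u)+o(1))v_N.\tag{5.2}$$
Also, with an $o(1)$ which is uniform on $Q$,
$$\langle f,\phi\rangle=\bar a\,v_N\int_Q(-\Delta u+o(1))\,\Phi_N.\tag{5.3}$$
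Finally, $E\|\Phi_N\|_{L^2}^2\le C\gamma_N/s_N^2\to0$.

**Lower bound:** By the last estimate and Proposition 4.1(iii), $\Phi_N\to u$ in probability under $\mu_N^f$. On the event $\|\Phi_N-u\|_{L^2}<\delta$, (5.3) gives $\langle f,\phi\rangle\le(2\mathcal E(u)+C\delta+o(1))v_N$. Changing measure and using (5.2), we get
$$\liminf v_N^{-1}\log\mu_N(\|\Phi_N-u\|_{L^2}<\delta)\ge-\mathcal E(u)-C\delta.$$
The lower bound for open sets follows, since $C_c^\infty(Q)$ is dense in $H_0^1(Q)$.

**Upper bound:** Let $w\in H^1_0(Q)$. Markov's inequality, (5.2) and (5.3) give
$$\lim_{\delta\to0}\limsup v_N^{-1}\log\mu_N(\|\Phi_N-w\|_{L^2}<\delta)\le-\sup_u\Big(\bar a\int\nabla u\cdot\nabla w-\mathcal E(u)\Big)=-\mathcal E(w).\tag{5.4}$$
Fix $r>0$, and let $\mathcal K_r=\{\mathcal E\le Cr\}$ with $C$ large. By multilinear interpolation, the profile of every element of $\mathcal B_{rv_N}$ is within $O(1/N)$ of the compact set $\mathcal K_r$. Apply (3.1) to $A=\{\|\Phi_N\|_{L^2}\le\delta\}$. For every $\delta>0$ and large $N$,
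$$\mu_N\big(\operatorname{dist}(\Phi_N,\mathcal K_r)>2\delta\big)\le2e^{-c_-rv_N/4}.$$
Given a closed set $F$, cover $\mathcal K_r$ by finitely many small open balls, each of which is either disjoint from $F$ or centred in $F\cap\mathcal K_r$. These balls cover a neighbourhood of $\mathcal K_r$. By (5.4),
$$\limsup v_N^{-1}\log\mu_N(\Phi_N\in F)\le-\min\big(\inf\nolimits_F\mathcal E,\ c_-r/4\big).$$
We conclude by letting $r\to\infty$. ∎

## 6 Extreme values

Let $\ell_N=\lfloor N^{2/d}/\log N\rfloor$. This section is devoted to the following description of the spikes. By symmetry, it also holds for $-\phi$.

**Proposition 6.1.** *Let $\varepsilon\in(0,1)$.*

*(i) Uniformly in $x\in\Lambda_N$, $\mu_N(\phi(x)\ge(1+\varepsilon)t_N)=o(N^{-2})$.*

*(ii) Uniformly over cubes $S\subset D_N$ of side $\ell_N$, $\mu_N(\max_S\phi\ge(1-\varepsilon)t_N)\to1$.*

### 6.1 Dimensions three and higher

Let $B_R=[-R,R]^d\cap\mathbb Z^d$ and $2^*=2d/(d-2)$. For a cube $B$, we write $H_B$ and $\|\nabla\phi\|_{2,B}$ for the energy and the norm restricted to edges within $B$. We first show that a spike can be localized.

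**Lemma 6.2.** *For every $\varepsilon>0$, the following holds for all large $R$. If $\|\nabla\phi\|_{2,B_R}+\|\phi\|_{2^*,B_R}\le t$, there is a function $h$ supported in $B_R$ such that $h(0)=\phi(0)$ and $H(h)\le H_{B_R}(\phi)+\varepsilon t^2$.*

*Proof.* Let $R>2\cdot4^K$. The annuli $\{r\le|y|_\infty\le2r\}$, for $r=4,4^2,\dots,4^K$, are disjoint. One of them, say $A$, carries at most a fraction $3/K$ of both $\sum|\nabla\phi|^2$ and $\sum|\phi|^{2^*}$. Let $h=\zeta\phi$, where $\zeta$ decreases linearly in $|y|_\infty$ from $1$ to $0$ across $A$. By Hölder's inequality, the energy of $h$ in $A$ is at most
$$C\big(\|\nabla\phi\|_{2,A}^2+r^{-2}\|\phi\|_{2,A}^2\big)\le C\big(\|\nabla\phi\|_{2,A}^2+\|\phi\|^2_{2^*,A}\big)\le CK^{-2/2^*}t^2.$$
It suffices to take $K$ large. ∎

In the next two proofs we use that $I(t)/t$ is non-decreasing for $t>0$, by convexity.

**Lemma 6.3.** *For every $\varepsilon>0$, $\sup_{N,x}\mu_N(\phi(x)\ge(1+\varepsilon)t)=o(e^{-I(t)})$ as $t\to\infty$.*

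*Proof.* Let $\delta>0$ be small. Let $B=x+B_R$, and let $\bar\phi$ be the average of $\phi$ over $B$. We claim that for $R$ large, depending on $\delta$, and all $t>0$,
$$\phi(x)-\bar\phi\ge t\quad\Longrightarrow\quad H_B(\phi)\ge(1-\delta)I(t).\tag{6.1}$$
We may assume that $H_B(\phi)\le I(t)$, so that $\|\nabla\phi\|_{2,B}\le Ct$. The Sobolev–Poincaré inequality gives $\|\phi-\bar\phi\|_{2^*,B}\le Ct$, with $C$ independent of $R$. Lemma 6.2, applied to $\phi-\bar\phi$, then gives $I(t)\le H_B(\phi)+\delta I(t)$. This proves (6.1).

For $0\le s<1$, the probability measure proportional to $e^{sH_B}\mu_N$ is symmetric and satisfies (3.2) with $c=(1-s)c_-$. Under this measure, each gradient has second moment at most $1/((1-s)c_-)$. Therefore
$$\frac d{ds}\log Ee^{sH_B}\le\frac{CR^d}{1-s},$$
and $Ee^{(1-\delta)H_B}\le C_{R,\delta}$. Using (6.1), and (3.3) for $\bar\phi$, we obtain
$$\mu_N(\phi(x)\ge(1+\delta)t)\le C_{R,\delta}\,e^{-(1-\delta)^2I(t)}+e^{-c\delta^2R^{d-2}t^2}.$$
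For large $R$, the last term is at most $e^{-I(t)}$. Now replace $t$ by $(1+3\delta)t$. For small $\delta$ we have $(1-\delta)^2(1+3\delta)>1$ and $(1+\delta)(1+3\delta)\le1+\varepsilon$, which gives the result. ∎

**Lemma 6.4.** *Let $t=t(N)\to\infty$, and let $S\subset\Lambda_N$ be cubes with $\log|S|\ge(1-o(1))I(t)$. Then for every $\varepsilon\in(0,1)$, $\mu_N(\max_S\phi\ge(1-\varepsilon)t)\to1$.*

*Proof.* We have $I((1-\varepsilon/2)t)\le(1-\varepsilon/2)I(t)$. Apply the Sobolev inequality and Lemma 6.2 to a near-minimizer. This gives $R=R(\varepsilon)$ and a function $h$ supported in $B_R$ with
$$h(0)=(1-\varepsilon/2)t,\qquad H(h)\le(1-\varepsilon/3)I(t).$$
Place at least $c_R|S|$ disjoint cubes $x_m+B_{R+1}$ in $S$, and condition on $\phi$ outside the cubes $x_m+B_R$. The fields in these smaller cubes are then independent. Call $m$ good if $|\phi|\le\sqrt t$ on the outer boundary of $x_m+B_R$. Since $E\phi(y)^2\le C$, at least half of the indices are good with probability $1-o(1)$.

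In each cube, the conditional partition function is at most $(\int e^{-V})^{|B_R|}$, as one sees by keeping only the edges $(y,y+e_1)$ with $y$ in the cube. Let $m$ be good, and consider the configurations with $|\phi-h(\cdot-x_m)|\le1$ in $x_m+B_R$. They have volume at least $1$, and their energy on the edges touching this cube is at most $H(h)+C_Rt^{3/2}$. Hence, for large $t$, the conditional probability that $\phi(x_m)\ge(1-\varepsilon)t$ is at least $e^{-(1-\varepsilon/4)I(t)}$. The result follows because $|S|e^{-(1-\varepsilon/4)I(t)}\to\infty$. ∎

For $d\ge3$, Proposition 6.1 is the case $t=t_N$ of these two lemmas.

### 6.2 Dimension two

In the plane, the energy of a spike is spread over all scales, and Proposition 4.1 applies to it. Fix a smooth function $\zeta$, equal to $1$ on $\{|y|\le1/2\}$ and to $0$ on $\{|y|\ge1\}$. For large $r$, let
$$k_r(y)=\zeta(y/r)\Big(\frac{\log r}{2\pi}-\mathfrak g(y)\Big),\qquad\rho_r=\delta_0-Lk_r .$$
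We denote by $k_r^x$ and $\rho_r^x$ the translates centred at $x$. By (3.4),
$$k_r(y)=\frac1{2\pi}\log_+\frac r{1+|y|}+O(1),\qquad|\nabla k_r(y)|\le\frac C{1+|y|},\qquad|\rho_r(y)|\le\frac C{r^2}1_{|y|\le2r}.$$
In particular, $\mathcal R(k_r)=O(1)$ and $\|k_r\|_1\le Cr^2$. For $s\le r$, it follows that
$$\langle\nabla k_r^x,\nabla k_s^y\rangle=k_s^y(x)-\langle\rho_r^x,k_s^y\rangle=\frac1{2\pi}\log_+\frac s{1+|x-y|}+O(1).\tag{6.2}$$
If $x$ is at distance $R\ge4r$ from $\Lambda_N^c$, then by (3.5),
$$\phi(x)=\langle Lk_r^x,\phi\rangle+\langle\rho_r^x,\phi\rangle,\qquad\langle\rho_r^x,G_N\rho_r^x\rangle\le C\log(R/r).\tag{6.3}$$

Put $\lambda=\sqrt{8\pi\bar a}$, so that $\lambda t_N=4\log N$. Let $k$ be a sum of at most two functions $k_r^x$ supported in the bulk. Proposition 4.1, with $h=\lambda k/\bar a$ and $v_N=\log N$, gives uniformly
$$\log Ee^{\lambda\langle Lk,\phi\rangle}=4\pi\|\nabla k\|_2^2+o(\log N).\tag{6.4}$$

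*Proof of Proposition 6.1 for $d=2$.* (i) Let $R$ be the distance from $x$ to $\Lambda_N^c$. If $R\le4r_N$, then $G_N(x,x)\le C\sqrt{\log N}$, and (3.3) suffices. Otherwise, we use (6.3) with $r=R/4$. By (6.2) and (6.4),
$$\mu_N\big(\langle Lk_r^x,\phi\rangle\ge(1+\varepsilon/2)t_N\big)\le N^{2-4(1+\varepsilon/2)+o(1)}=o(N^{-2}).$$
By (3.3), the term $\langle\rho_r^x,\phi\rangle$ exceeds $\varepsilon t_N/2$ with probability at most $e^{-c\varepsilon^2(\log N)^2}$.

(ii) We use a second moment argument with finitely many scales, as in [19] and [4], and then Lemma 3.1. Fix a large integer $K$, and let $\beta=1-1/K$. For $x\in S$, put
$$Y_0(x)=0,\qquad Y_j(x)=\langle Lk^x_{N^{j/K}},\phi\rangle\quad(1\le j<K),$$
$$A_x=\{Y_j(x)\ge(j-1)t_N/K\text{ for all }0\le j<K\}.$$
Consider the measure tilted by $e^{\lambda Y_{K-1}(x)}$. Under it, $Y_j(x)$ has mean $jt_N/K+o(\log N)$, by Proposition 4.1(i) and (6.2). Its variance is $O(\log N)$, by (3.2). So with tilted probability $1-o(1)$, the event $A_x$ holds and $\lambda Y_{K-1}(x)=(4\beta+o(1))\log N$. Changing measure and using (6.4), we find
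$$\mu_N(A_x)\ge N^{-2\beta-o(1)}.$$

Now let $x,y\in S$ with $N^{m/K}\le1+|x-y|<N^{(m+1)/K}$, where $0\le m<K$. On $A_x\cap A_y$,
$$Y_{K-1}(x)+Y_m(y)\ge(\beta+m/K-2/K)\,t_N .$$
By (6.2), the cross term in (6.4) for this sum is $O(1)$. Markov's inequality gives
$$\mu_N(A_x\cap A_y)\le N^{-2\beta-2m/K+8/K+o(1)}.$$
There are at most $CN^{2+2(m+1)/K}$ such pairs, and $|S|=N^{2-o(1)}$. The variable $X=\sum_{x\in S}1_{A_x}$ thus satisfies $EX\ge N^{2/K-o(1)}$ and $EX^2\le N^{12/K+o(1)}$. Setting $M=\max_SY_{K-1}$, we obtain for large $N$
$$\mu_N\big(M\ge(1-2/K)t_N\big)\ge\mu_N(X>0)\ge N^{-9/K}.$$

By (6.2), $M$ is $\sqrt{\log N}$-Lipschitz for the norm $\|\nabla\cdot\|_2$. If $2/K\le\varepsilon/4$, Lemma 3.1 therefore gives
$$\mu_N\big(M\le(1-\varepsilon/2)t_N\big)\le N^{9/K-c\varepsilon^2}.$$
Finally, by (6.3) and (3.3),
$$\mu_N\big(\max_S|\phi-Y_{K-1}|\ge\varepsilon t_N/2\big)\le2N^{2-c\varepsilon^2K}.$$
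The constant $c$ does not depend on $K$. Both bounds tend to $0$ when $K$ is large enough. ∎

*Proof of Theorem 2.5.* For $d\ge3$, the upper bound follows from Lemma 6.3 with $t=m_N$ and a union bound. The lower bound is Lemma 6.4 with $S=\Lambda_N$. For $d=2$, we use the two parts of Proposition 6.1 in the same way. ∎

## 7 Deterministic equivalent for the wall constraint

From now on $s_N=t_N$, which satisfies the assumptions of Theorem 2.1, and $v_N=N^{d-2}t_N^2$. We show that for a translate of a typical interface, the constraint $\phi\ge0$ on $D_N$ forces the profile to be essentially at least $1$ on $D$. The estimate is uniform in the translation.

**Proposition 7.1.** *For every $\varepsilon\in(0,1)$ there are closed sets $A_N\subset\mathcal H_N$ with $\mu_N(A_N)\to1$ and the following property. For every $r>0$ and every $\phi\in(A_N+\mathcal B_{rv_N})\cap\Omega_N^+(D)$,*
$$\|(1-\Phi_N)_+\|_{L^2(D)}\le C\varepsilon+C\sqrt{r/\log N},$$
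*where $C$ depends only on $d$.*

*Proof.* Tile $\mathbb Z^d$ by cubes of side $\ell_N$. Say that a tile $S\subset D_N$ is *deep* for $\psi\in\mathcal H_N$ if it contains a site $x_S$ with $\psi(x_S)\le-(1-\varepsilon)t_N$. Let $A_N$ be the set of $\psi$ such that $\|\psi\|_2^2\le\varepsilon^2N^dt_N^2$ and the deep tiles cover all but at most $\varepsilon^2N^d$ sites of $D_N$. This set is closed. We have $\ell_N=o(N)$ and $\gamma_N=o(t_N^2)$, so Proposition 6.1(ii) and Markov's inequality give $\mu_N(A_N)\to1$.

Let $\phi=\psi+h\in\Omega_N^+(D)$, with $\psi\in A_N$ and $h\in\mathcal B_{rv_N}$. If $S$ is deep, then $h(x_S)\ge(1-\varepsilon)t_N$. Hence, for $y\in S$,
$$(t_N-\phi(y))_+\le\varepsilon t_N+|\psi(y)|+|h(y)-h(x_S)|.\tag{7.1}$$
The effective resistance between two sites of $S$, within $S$, is at most $C\gamma_N$ (see [22, Chapter 2]). This means that $|h(y)-h(x_S)|^2\le C\gamma_N\|\nabla h\|_{2,S}^2$. Since $\ell_N^d\gamma_N\le N^2/\log N$, we get
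$$\sum_{S\text{ deep}}\ \sum_{y\in S}|h(y)-h(x_S)|^2\le C\ell_N^d\gamma_N\,rv_N\le\frac{Cr}{\log N}N^dt_N^2.\tag{7.2}$$
At the remaining sites of $D_N$, of which there are at most $\varepsilon^2N^d$, we have $(t_N-\phi)_+\le t_N$. Combining this with (7.1) and (7.2) gives the result. ∎

**Corollary 7.2.** *For every $\varepsilon>0$,*
$$\lim_{N\to\infty}v_N^{-1}\log\mu_N\big(\Omega_N^+(D)\cap\{\|(1-\Phi_N)_+\|_{L^2(D)}>\varepsilon\}\big)=-\infty .$$

*Proof.* Apply Proposition 7.1 with a small multiple of $\varepsilon$. For each fixed $r$ and large $N$, the event is disjoint from $A_N+\mathcal B_{rv_N}$. By (3.1), its probability is at most $2e^{-c_-rv_N/4}$. ∎

## 8 Application to entropic repulsion

For the lower bound, we need the translation produced by an external field to be accurate at every site of the wall.

**Lemma 8.1.** *Let $u\in C_c^\infty(Q)$, and define $h$ and $f$ by (5.1). Then $t_N^{-1}\max_{D_N}|\phi^f-\phi-h|\to0$ in probability.*

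*Proof.* The difference $w=\phi^f-\phi$ is a stationary solution of (3.6) in $\Lambda_N$ with zero boundary values, and $\|f\|_\infty\le Ct_NN^{-2}$. By (N1), the homogeneous equation in $\Lambda_N$ halves the supremum norm within a time $CN^2$. Duhamel's formula then gives $|w|\le Ct_N$ at all times.

Let $\delta>0$ be small. By (N2) with $r=\delta N$, for $x\in D_N$ and $|y-x|\le\delta^2N$,
$$|(w-h)(x)-(w-h)(y)|\le C\delta^\alpha t_N .$$
Averaging over $y$, we obtain
$$\max_{D_N}|w-h|\le C\delta^\alpha t_N+C(\delta^2N)^{-d/2}\|w-h\|_2 .$$
By Proposition 4.1(iii), the last term is $o(t_N)$ in probability. We conclude by letting $\delta\to0$. ∎

*Proof of Theorem 2.2.* **Lower bound:** Let $u\in C_c^\infty(Q)$ with $u>1$ on $\overline D$, and let $\varepsilon>0$ be small enough that $u>1+2\varepsilon$ on $\overline D$. Take $f$ as in (5.1).

Partition $D_N$ into $O(N^{d-2})$ sets of at most $N^2$ sites each. On any one of them, $\phi\ge-(1+\varepsilon)t_N$ with probability $1-o(1)$, by Proposition 6.1(i). By Lemma 8.1, $\phi^f-\phi\ge(1+\varepsilon)t_N$ on $D_N$ with probability $1-o(1)$. So for large $N$, $\phi^f$ is non-negative on each given set of the partition with probability at least $1/2$. The FKG inequality yields
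$$\mu_N^f(\Omega_N^+(D))\ge2^{-CN^{d-2}}=e^{-o(v_N)}.$$
By Proposition 4.1(i) and (3.3),
$$\mu_N^f\big(\langle f,\phi\rangle>(2\mathcal E(u)+\varepsilon)v_N\big)\le e^{-c\varepsilon^2v_N},$$
which is negligible in comparison. Changing measure and using (5.2), we get
$$\liminf v_N^{-1}\log\mu_N(\Omega_N^+(D))\ge-\mathcal E(u)-\varepsilon .$$
Letting $\varepsilon\to0$ and optimizing over $u$ gives the lower bound $-\frac{\bar a}2\operatorname{cap}(D)$.

**Upper bound:** For $\varepsilon,\delta\ge0$, consider the closed sets
$$F_{\varepsilon,\delta}=\{w\in L^2(Q):\ \|(1-w)_+\|_{L^2(D)}\le\varepsilon,\ \|w-u_D\|_{L^2(Q)}\ge\delta\}.$$
By Corollary 7.2 and Theorem 2.1, for every $\varepsilon>0$,
$$\limsup v_N^{-1}\log\mu_N\big(\Omega_N^+(D)\cap\{\|\Phi_N-u_D\|_{L^2}\ge\delta\}\big)\le-\inf_{F_{\varepsilon,\delta}}\mathcal E .$$
As $\mathcal E$ has compact level sets, this infimum increases to $\min_{F_{0,\delta}}\mathcal E$ when $\varepsilon\downarrow0$. For $\delta=0$ the minimum is $\frac{\bar a}2\operatorname{cap}(D)$, which proves the upper bound. For $\delta>0$ it is strictly larger, by uniqueness of $u_D$. Dividing by $\mu_N(\Omega_N^+(D))$ gives the convergence of the profile. ∎

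*Proof of Theorem 2.3.* Let $\mu_N^+=\mu_N(\,\cdot\mid\phi\ge0\text{ on }\Lambda_N)$. By the FKG inequality, it dominates $\mu_N(\,\cdot\mid\Omega_N^+(D))$ for every $D$ as above. By Theorem 2.2, $\|(1-\Phi_N)_+\|_{L^2(D)}\to0$ in probability under $\mu_N^+$. Since $(1-\Phi_N)_+\le1$ and $Q\setminus D$ can have arbitrarily small measure, the same holds in $L^2(Q)$.

For the other direction, let $s=(1+\varepsilon)t_N$. Raising the boundary values from $0$ to $s$ shows that $\mu_N^+$ is dominated by the law of $s+\phi$ under $\mu_N(\,\cdot\mid\phi\ge-s\text{ on }\Lambda_N)$. By the FKG inequality and Proposition 6.1(i), for large $N$,
$$\mu_N(\phi\ge-s\text{ on }\Lambda_N)\ge(1-N^{-2})^{|\Lambda_N|}=e^{-o(v_N)}.$$
By Theorem 2.1, $\mu_N(\|\Phi_N\|_{L^2}\ge\delta)\le e^{-c_\delta v_N}$ for every $\delta>0$ and large $N$. So $\Phi_N$ still tends to $0$ under this conditioning. It follows that $\|(\Phi_N-1-\varepsilon)_+\|_{L^2(Q)}\to0$ in probability under $\mu_N^+$. As $\varepsilon$ is arbitrary, the theorem is proved. ∎

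## References

[1] S. Armstrong and P. Dario. Quantitative hydrodynamic limits of the Langevin dynamics for gradient interface models. *Electron. J. Probab.* 29, 2024.

[2] S. Armstrong and W. Wu. $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model. *Comm. Pure Appl. Math.* 75, 2022.

[3] F. Augeri. On heavy-tail phenomena in some large deviations problems. arXiv preprint, 2017.

[4] D. Belius and W. Wu. Maximum of the Ginzburg–Landau fields. *Ann. Probab.* 48, 2020.

[5] E. Bolthausen, J.-D. Deuschel and G. Giacomin. Entropic repulsion and the maximum of the two-dimensional harmonic crystal. *Ann. Probab.* 29, 2001.

[6] E. Bolthausen, J.-D. Deuschel and O. Zeitouni. Entropic repulsion of the lattice free field. *Comm. Math. Phys.* 170, 1995.

[7] H. J. Brascamp and E. H. Lieb. On extensions of the Brunn–Minkowski and Prékopa–Leindler theorems. *J. Funct. Anal.* 22, 1976.

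[8] A. Chiarini and E. Pasqui. Hard wall repulsion for the discrete Gaussian free field in random environment on $\mathbb Z^d$, $d\ge3$. Preprint, 2025.

[9] D. Cioranescu and F. Murat. Un terme étrange venu d'ailleurs. *Collège de France Seminar*, Vol. II. Pitman, 1982.

[10] J. G. Conlon and T. Spencer. A strong central limit theorem for a class of random surfaces. *Comm. Math. Phys.* 325, 2014.

[11] T. Delmotte and J.-D. Deuschel. On estimating the derivatives of symmetric diffusions in stationary random environment, with applications to $\nabla\phi$ interface model. *Probab. Theory Related Fields* 133, 2005.

[12] J.-D. Deuschel. Entropic repulsion of the lattice free field II. The 0-boundary case. *Comm. Math. Phys.* 181, 1996.

[13] J.-D. Deuschel and G. Giacomin. Entropic repulsion for massless fields. *Stochastic Process. Appl.* 89, 2000.

[14] J.-D. Deuschel, G. Giacomin and D. Ioffe. Large deviations and concentration properties for $\nabla\varphi$ interface models. *Probab. Theory Related Fields* 117, 2000.

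[15] T. Funaki. Stochastic interface models. *Lecture Notes in Math.* 1869. Springer, 2005.

[16] T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg–Landau $\nabla\phi$ interface model. *Comm. Math. Phys.* 185, 1997.

[17] G. Giacomin, S. Olla and H. Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. *Ann. Probab.* 29, 2001.

[18] V. V. Jikov, S. M. Kozlov and O. A. Oleinik. *Homogenization of Differential Operators and Integral Functionals*. Springer, 1994.

[19] N. Kistler. Derrida's random energy models. *Lecture Notes in Math.* 2143. Springer, 2015.

[20] G. F. Lawler and V. Limic. *Random Walk: A Modern Introduction*. Cambridge University Press, 2010.

[21] M. Ledoux. A note on large deviations for Wiener chaos. *Séminaire de Probabilités XXIV*. Springer, 1990.

[22] R. Lyons and Y. Peres. *Probability on Trees and Networks*. Cambridge University Press, 2016.

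[23] A. Magazinov and R. Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. *Ann. Probab.* 50, 2022.

[24] B. Maurey. Some deviation inequalities. *Geom. Funct. Anal.* 1, 1991.

[25] J. Miller. Fluctuations for the Ginzburg–Landau $\nabla\phi$ interface model on a bounded domain. *Comm. Math. Phys.* 308, 2011.

[26] A. Naddaf and T. Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. *Comm. Math. Phys.* 183, 1997.

[27] Y. Velenik. Localization and delocalization of random interfaces. *Probab. Surv.* 3, 2006.
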